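# Cheap Moduli of Polynomial Foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take a holomorphic foliation of $\mathbb CP^2$ of degree at least two whose singular points are all complex hyperbolic. We prove that the multipliers of finitely many of its complex limit cycles are local coordinates on the space of foliations modulo projective maps. For a generic foliation, absolute values of multipliers suffice. In particular, a generic foliation of any degree $d\ge2$ is Lipschitz rigid, although it may be structurally stable.

## 1. Introduction

In 1978, Yu. Ilyashenko [I] found that the dynamics of a generic polynomial vector field in $\mathbb C^2$ locally determines its foliation up to an affine map. His argument uses the invariant line at infinity, which a generic foliation of $\mathbb CP^2$ does not have. For such foliations, topological rigidity can fail. A. Alvarez and B. Deroin [AD] found structurally stable foliations of degree two, and S. Gehlawat [G] found them in every degree.

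One therefore needs numerical invariants. The classical ones are the Baum–Bott indices of the singular points. A. Lins Neto and J. V. Pereira [LNP] proved that in degree $d$ exactly $d^2+d$ of them are independent. However, up to projective maps a foliation depends on
$$N=d^2+4d-6$$
parameters, so $3d-6$ parameters are missing.

This leaves the *multiplier rigidity problem*. Do the multipliers of complex limit cycles supply the missing parameters, or can one deform a foliation while keeping all of them fixed? It is the counterpart for foliations of the question that C. McMullen [M] settled for rational maps, though we have not seen it printed in exactly this form.

We solve this problem in every degree. The tool is the construction of limit cycles by N. Goncharuk and Yu. Kudryashov [GK], who compose one return map of a separatrix with high powers of its linear holonomy. We need neither an invariant line nor dense leaves.

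Let $\mathfrak F_d$ be the space of foliations of $\mathbb CP^2$ of degree $d$. Its dimension is $d^2+4d+2=N+8$.

**Definition 1.** A singular point is *complex hyperbolic* if its eigenvalues are non-zero and have a non-real ratio. We write $\mathcal H_d\subset\mathfrak F_d$ for the open set of full measure formed by the foliations that have only such singular points.

**Definition 2.** The *multiplier* $\mu_c$ of a leafwise loop $c$ is the derivative of its holonomy. If $|\mu_c|\ne1$, then $c$ represents a *hyperbolic limit cycle*.

A hyperbolic limit cycle survives small perturbations. So $\mu_c$ is a holomorphic function near the given point of $\mathfrak F_d$, invariant under projective maps close to the identity.

**Definition 3.** Functions with this invariance are *local moduli* at $\mathcal F$ if their differentials at $\mathcal F$ are linearly independent, and their common kernel is the tangent space to the $PGL_3(\mathbb C)$-orbit of $\mathcal F$.

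Local moduli are coordinates on a small slice transversal to the orbit. Hence two foliations near $\mathcal F$ with equal local moduli differ by a projective map close to the identity.

**Main Theorem.** *Let $d\ge2$.*

*(a) Every $\mathcal F\in\mathcal H_d$ has $N$ hyperbolic limit cycles whose multipliers are local moduli at $\mathcal F$.*

*(b) There is an open subset $\mathcal H_d'\subset\mathcal H_d$ of full measure with the following property. Every $\mathcal F\in\mathcal H'_d$ has $2N$ hyperbolic limit cycles such that the absolute values of their multipliers are real local moduli at $\mathcal F$.*

*Remark.* The theorem is local. We do not prove that distant foliations with the same multipliers are projectively equivalent. It does have the following global consequence, in which the cycles are not marked.

**Corollary 1.** *Let $\Sigma\subset\mathbb C$ be countable. Up to projective equivalence, at most countably many foliations of $\mathcal H_d$ have the multipliers of all their hyperbolic limit cycles in $\Sigma$.*

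*Proof.* Cover $\mathcal H_d$ by countably many neighborhoods provided by (a). In each of them, the projective class of such a foliation is determined by a point of $\Sigma^N$. ∎

## 2. Corollaries of the Main Theorem concerning rigidity

### 2.1. Two notions of rigidity

We call $\mathcal F$ *topologically rigid* in a class of foliations if the following holds. Whenever a foliation of this class is sufficiently close to $\mathcal F$, and is the image of $\mathcal F$ under a homeomorphism sufficiently $C^0$-close to the identity, it is projectively equivalent to $\mathcal F$.

We call $\mathcal F$ *Lipschitz rigid* if this holds for bi-Lipschitz homeomorphisms. No bound on the Lipschitz constants is imposed.

### 2.2. Foliations of $\mathbb CP^2$

F. Loray and J. Rebelo [LR] constructed a non-empty open set of topologically rigid foliations in each degree $d\ge 2$. Their leaves are dense. The opposite behavior occurs near the Jouanolou foliation, given by the homogeneous vector field $y^d\partial_x+z^d\partial_y+x^d\partial_z$.

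**Theorem 1** ([AD] for $d=2$, [G] for all $d\ge2$). *The Jouanolou foliation of degree $d$ is topologically equivalent to all nearby foliations of $\mathfrak F_d$.*

So topological rigidity is not generic in any degree. Lipschitz rigidity is.

**Corollary 2.** *Every $\mathcal F\in\mathcal H'_d$ is Lipschitz rigid in $\mathfrak F_d$.*

*Proof.* Let $c_1,\dots,c_{2N}$ be loops provided by (b). Let a bi-Lipschitz map $H$ close to the identity take $\mathcal F$ to a nearby foliation. The leafwise loop $H(c_j)$ is close to $c_j$, so it represents the continuation of this cycle. The map $H$ induces a bi-Lipschitz conjugacy between the two holonomy germs. Such a conjugacy preserves the exponential rate of contraction or expansion, hence preserves $|\mu_{c_j}|$. Thus the two foliations have equal local moduli. ∎

In particular, Corollary 2 applies to almost every foliation in the structurally stable neighborhoods of Theorem 1.

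### 2.3. Foliations of $\mathbb C^2$

Let $\mathcal A_d\subset\mathfrak F_d$ consist of the foliations that leave the line at infinity invariant. A generic foliation of this class is topologically rigid in it [I].

For $d=2$, Yu. Ilyashenko and V. Moldavskis [IM] used the Baum–Bott indices to determine a generic foliation up to finitely many choices. V. Ramírez [R] then proved that generic topologically equivalent foliations of $\mathcal A_2$ are affine equivalent. For $d\ge3$ there are too few indices, and limit cycles can take their place.

**Corollary 3.** *Every $\mathcal F\in\mathcal A_d\cap\mathcal H_d$ has finitely many hyperbolic limit cycles whose multipliers determine a nearby foliation of $\mathcal A_d$ up to an affine map.*

*Proof.* By (a), two nearby foliations with the same multipliers differ by a projective map close to the identity. It sends each of the $d+1$ singular points at infinity to the nearby singular point of the second foliation, which is also at infinity. So the map is affine. ∎

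## 3. A hint for reading the holonomy from multipliers

Let $\mathcal F_\varepsilon$ be a holomorphic family with $\mathcal F_0=\mathcal F$. A dot denotes $\partial/\partial\varepsilon$ at $\varepsilon=0$, and a prime denotes the derivative in the phase variable.

Let $\alpha$ be a loop on a leaf $L$ of $\mathcal F$ with multiplier $\nu$, $|\nu|<1$. On a small cross-section $T$, choose a Koenigs coordinate $w$ depending holomorphically on $\varepsilon$. The holonomy along $\alpha$ becomes $w\mapsto\nu_\varepsilon w$. We take $T$ to be a round disc in this coordinate, contained in a flow box.

A *return* is the holonomy germ $M=M_\varepsilon$ along a path in $L$ from $0\in T$ to a point of $T$. For large $n$, the map $\nu_\varepsilon^nM_\varepsilon$ contracts a fixed small disc around $0$ into itself. Its fixed point $p_n(\varepsilon)$ gives a hyperbolic limit cycle. This is the construction of [GK]. We call $\alpha$ and all these cycles, for all returns, the *cheap cycles*. They lie in $\overline L$, because $p_n(0)$ is the limit of the iterates of $0$.

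In [GK], the rapid decay of their multipliers gives homological independence. We use the coefficient of this decay. For rational maps, multipliers near a homoclinic orbit were used in a similar way in [EvS, JX].

**Proposition 1.** *Let $M$ be a return and $q=M(0)$. Let $g$ be the holonomy along a path in $L$ from $q$ to a point of $T$. If $\dot\mu_c/\mu_c$ is zero (respectively, purely imaginary) for all cheap cycles $c$, then so is*
$$\frac{\dot g'(q)}{g'(q)}+\frac{g''(q)}{g'(q)}\,\dot M(0).\tag{1}$$

*Proof.* The cycle through $p_n$ has multiplier $\mu_n=\nu_\varepsilon^nM'_\varepsilon(p_n(\varepsilon))$, and $p_n(\varepsilon)\to0$ uniformly for small complex $\varepsilon$. By the Cauchy estimates,
$$\frac{\dot\mu_n}{\mu_n}-n\frac{\dot\nu}{\nu}\longrightarrow\frac{\dot M'(0)}{M'(0)}.$$
So the limit is zero (respectively, purely imaginary). The same is true for the return $g\circ M$. The difference of the two limits is the logarithmic derivative of $g_\varepsilon'(M_\varepsilon(0))$, which equals (1). ∎

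Suppose that (1) vanishes and $g''(q)\ne0$. Then the velocity $\dot M(0)$ of the point $q$ is expressed through the single map $g$, however long the path defining $M$ may be. This use of non-linearity comes from D. Sullivan's rigidity theorem for conformal repellers [S].

## 4. Proof of the Main Theorem

Section 4.1 derives the theorem from four lemmas, which are proved in Section 4.2.

### 4.1. Proof modulo technical lemmas

Fix $\mathcal F\in\mathcal H_d$. Leaves do not contain singular points, and closures are taken in $\mathbb CP^2$.

A *base* consists of a leaf $L$, a loop $\alpha\subset L$ with multiplier $|\nu|<1$, and a compact set $K\subset\overline L$. We require that $L$ meet cross-sections in sets without isolated points, and that one of the following hold.

- **(i)** $K=\overline L$, and every leaf contained in $K$ is dense in $K$.
- **(ii)** The loop $\alpha$ goes around a singular point on one of its local separatrices, and $K$ is an irreducible algebraic curve containing the other.

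**Lemma 1.** *A base exists. If $\mathcal F$ has no invariant algebraic curve, then it has a base of type (i), and any leafwise loop in $K$ with multiplier of absolute value less than one can serve as $\alpha$.*

Choose an affine chart containing all the singular points. Let $\omega$ be a polynomial $1$-form with isolated zeros defining $\mathcal F$ there. Fix a holomorphic family $\mathcal F_\varepsilon$ through $\mathcal F$, and let $f_\varepsilon$ denote a submersive first integral of $\mathcal F_\varepsilon$ in a flow box, with $f=f_0$. We use two kinds of *structures*.

An *affine structure* is a closed meromorphic $1$-form $\eta$ with $d\omega=\eta\wedge\omega$. In a flow box, such forms are exactly
$$\eta=d\log(\omega/df)+\varphi(f)\,df,\qquad\varphi\text{ meromorphic}.\tag{2}$$

An *infinitesimal conjugacy* is a holomorphic vector field $Z$, taken modulo fields tangent to $\mathcal F$, whose flow carries $\mathcal F$ to $\mathcal F_\varepsilon$ to first order. In a flow box this means
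$$\dot f+Zf=X(f),\qquad X\text{ holomorphic}.\tag{3}$$
It is a section of the normal bundle of $\mathcal F$, and is determined by the meromorphic function $\omega(Z)$.

By (2) and (3), a germ of either structure has a unique continuation along every leafwise path. Normalize $f_\varepsilon$ to equal the coordinate on a cross-section. Then continuation along a path with holonomy $k_\varepsilon$ replaces $X$ by the function $\tilde X$ given by
$$\tilde X\circ k=\dot k+k'X.\tag{4}$$

**Lemma 2.** *Suppose that a structure is single-valued near a small circle around a singular point on one of its separatrices. Then it extends to a bidisc around this point. An infinitesimal conjugacy extends as a holomorphic vector field. An affine structure has a pole on at least one of the two separatrices.*

**Lemma 3.** *Let $(L,\alpha,K)$ be a base, and let $W\subset T$ be a disc around $0$. Let $\sigma$ be a structure on a flow box with cross-section $W$. Suppose that continuation along each path in $L$ with both ends in $W$ takes the germ of $\sigma$ to the germ of $\sigma$. Then $\sigma$ extends meromorphically to $\mathbb CP^2$. If $\sigma$ is an infinitesimal conjugacy, the extension is a holomorphic section of the normal bundle.*

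**Lemma 4.** *There is no affine structure on the whole of $\mathbb CP^2$.*

Fix a base and use the notation of Section 3.

**Step 1: some return $G$ has $G''(0)\neq0$.** Suppose not. Let $g$ be the holonomy along a path in $L$ from $q\in T$ to a point of $T$, and choose a return $M$ with $M(0)=q$. Both $M$ and $g\circ M$ have zero second derivative at $0$, so $g''(q)=0$.

The same applies to all points of $L\cap T$ near $q$. They accumulate at $q$, so $g$ is affine. Therefore the structure $d\log(\omega/df)$, where $f|_T=w$, satisfies the assumption of Lemma 3. This contradicts Lemma 4.

**Step 2: stationary multipliers give a conjugacy along $L$.** Suppose that $\dot\mu_c=0$ for all cheap cycles. Take a disc $W\ni0$ on which $G$ is defined and $G''\ne0$. Put $X=-\dot G'/G''$. By Proposition 1,
$$\dot M(0)=X(M(0))\quad\text{for every return } M \text{ with } M(0)\in W.\tag{5}$$

Let $k$ be the holonomy along a path in $L$ from $q_0\in W$ to a point of $W$. For $q\in L\cap W$ near $q_0$, choose a return $M$ with $M(0)=q$. Applying (5) to $M$ and to $k\circ M$ gives
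$$X(k(q))=\dot k(q)+k'(q)X(q).\tag{6}$$
Such points $q$ accumulate at $q_0$, so (6) is an identity of germs. By (4), the infinitesimal conjugacy defined by $X$ satisfies the assumption of Lemma 3.

**Step 3: absolute values suffice if $\nu\notin\mathbb R$.** Now suppose that $\nu\notin\mathbb R$, and only that $\operatorname{Re}(\dot\mu_c/\mu_c)=0$ for all cheap cycles.

Apply Proposition 1 to $g=G$ and to $g(w)=G(\nu w)$. The corresponding values of $g''/g'$ at $0$ are non-zero and have ratio $\nu$. So these two coefficients are linearly independent over $\mathbb R$ on a small disc $W\ni0$. Solving the two real linear equations for $\dot M(0)$, we obtain (5) with a *real analytic* function $X$ on $W$. As before, (6) holds at the points of $L\cap W$ near $q_0$.

We claim that a real analytic germ $\phi$ at a point of $L\cap T$ is zero if it vanishes on $L\cap T$. Using holonomy, we may assume that the point is $0$. Suppose that $\phi\ne0$, and let $\phi_m$ be its lowest homogeneous part.

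For $q\in L\cap T$ and large $n$, we have $|\nu|^{-nm}\phi(\nu^nq)=0$. Pass to a subsequence along which $(\nu/|\nu|)^n\to1$. This gives $\phi_m(q)=0$. Hence $L\cap T$ lies in finitely many real lines through $0$.

Now take a return $M$ with $q=M(0)\ne0$. For large $n$, the point $M(\nu^nq)$ lies on the line $\mathbb Rq$. Thus the numbers
$$\frac{M(\nu^nq)-q}{q}=M'(0)\nu^n(1+o(1))$$
are real. The ratios of consecutive ones tend to $\nu$, a contradiction. The claim is proved.

So (6) is again an identity of germs. For the loop $\alpha$ it reads
$$X(\nu w)=\dot\nu w+\nu X(w).\tag{7}$$
The equality $\nu^a\bar\nu^b=\nu$ with integers $a,b\ge0$ holds only for $(a,b)=(1,0)$. Comparing Taylor coefficients, we get $X=cw$. Thus $X$ is holomorphic, and the conclusion of Step 2 holds.

**Step 4: the deformation is trivial.** Under the assumptions of Step 2 or Step 3, Lemma 3 gives a global holomorphic section of the normal bundle. By the identity theorem, it satisfies (3) in every flow box. By Lemma 2, it is represented by a holomorphic vector field near each singular point as well.

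We finish by the standard argument of X. Gómez-Mont [GM]. The differences of the local representatives form a cocycle with values in the tangent bundle of $\mathcal F$, which is $\mathcal O(1-d)$. Since $H^1(\mathbb CP^2,\mathcal O(1-d))=0$, there is a global representative $Z$.

The families $\mathcal F_\varepsilon$ and $\exp(\varepsilon Z)_*\mathcal F$ agree to first order at regular points. So the derivatives of their homogeneous defining forms differ by a multiple of the form defining $\mathcal F$. The factor is holomorphic off a finite subset of $\mathbb CP^2$, hence constant. Thus $\dot{\mathcal F}$ is tangent to the orbit of $\mathcal F$.

**Step 5: proof of (a).** First we show that the orbit has dimension $8$. Suppose that a non-zero projective vector field $Z$ preserves $\mathcal F$. It is not tangent to $\mathcal F$, because $\mathcal O(1-d)$ has no non-zero sections. Then $\omega/\omega(Z)$ is closed, and $d\log\omega(Z)$ contradicts Lemma 4.

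By Steps 2 and 4, the common kernel of the differentials $d\mu_c$ over all cheap cycles is the tangent space to the orbit. So they span a space of dimension $N$, and we choose a basis among them.

**Step 6: proof of (b).** Let $\mathcal H'_d$ be the set of foliations in $\mathcal H_d$ that have $2N$ hyperbolic limit cycles with $\mathbb R$-independent differentials $d|\mu_c|$. This set is open, and these functions are local moduli by the dimension count. By Steps 3 and 4, it contains each foliation that has a base with $\nu\notin\mathbb R$.

Foliations with an invariant algebraic curve form a null set by Jouanolou's theorem [J]. Let $\mathcal F\in\mathcal H_d\setminus\mathcal H_d'$ have no such curve. By Lemma 1, each cheap cycle can serve as $\alpha$, so all cheap cycles have real multipliers. By Step 5, one of them has $d\mu_c\ne0$.

The pairs formed by a foliation and a $C^1$ leafwise loop with $|\mu|\neq1$ make up a separable metric space. Near each pair, the multiplier is given by one holomorphic function of the foliation. So countably many holomorphic functions represent all the germs $\mu_c$. For each of them, the conditions $\mu\in\mathbb R$ and $d\mu\ne0$ define a real hypersurface. Hence $\mathcal H_d\setminus\mathcal H'_d$ is a null set. ∎

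### 4.2. Proofs of technical lemmas

By the Poincaré theorem with parameters (see [IY]), near a singular point $\mathcal F_\varepsilon$ is given by $z\,dw=\lambda_\varepsilon w\,dz$, in coordinates depending holomorphically on $\varepsilon$. We use small closed bidiscs in these coordinates. Every local leaf reaches the boundary of the bidisc. Every local leaf other than the two separatrices accumulates on all points of both. We begin with two observations.

**Saturated sets.** Call the closure of a non-empty union of leaves a *saturated set*. Such a set $S$ contains a germ of a complex curve through each of its points; at a singular point this is a separatrix. So a strictly plurisubharmonic function cannot attain a maximum on $S$. Therefore no neighborhood of $S$ embeds into a Stein surface. In particular, $S$ meets every algebraic curve.

Let $S'$ be the set of points of $S$ near which $S$ is not an analytic curve. It is closed, and its regular points form a union of leaves. If it contains a singular point, then $S$ contains a local leaf other than the separatrices, so $S'$ contains both separatrices. Thus either $S'$ is saturated, or it is empty and $S$ is algebraic by Chow's theorem.

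**Invariant curves.** Let $C$ be a reduced invariant algebraic curve of degree $m$. Its singularities are nodes, located at singular points of $\mathcal F$. Consider a component of degree $m_i$ with $\delta_i$ nodes of its own.

On its normalization, $\mathcal F$ gives a vector field with coefficients in $\mathcal O(d-1)$. The zeros are simple, and they are the preimages of the singular points of $\mathcal F$. By the genus formula, there are $m_i(d+2-m_i)+2\delta_i$ of them. The nodes of $C$ account for $2\delta_i+m_i(m-m_i)$. Summing over the components, we see that exactly $m(d+2-m)$ singular points of $\mathcal F$ are smooth points of $C$.

Hence $m\le d+2$, and we may take for $C$ the union of all invariant algebraic curves. It has at most $m(m-1)/2$ nodes. For $d\ge2$, the number of singular points of $\mathcal F$ on $C$ is therefore at most
$$\frac{m(2d+3-m)}2\le\frac{(d+1)(d+2)}2<d^2+d+1.\tag{8}$$
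The right-hand side is the total number of singular points. So some singular point lies on no invariant algebraic curve.

*Proof of Lemma 1.*

**Case I: there is no invariant algebraic curve.** Every leaf meets the compact complement of the open bidiscs. By Zorn's lemma, there is a minimal non-empty union of leaves that is closed in the set of regular points. Let $K$ be its closure. Every leaf in $K$ is dense in $K$.

Since $K$ is not algebraic, $K'$ contains a leaf, so $K'=K$. Hence each leaf in $K$ meets cross-sections in sets without isolated points. So any leafwise loop in $K$ with multiplier of absolute value less than one gives a base of type (i).

It remains to find such a loop. If $K$ contains a singular point, take a suitably oriented loop on a separatrix contained in $K$. Otherwise apply the theorem of Bonatti, Langevin and Moussu [BLM]: a minimal set of a foliation of $\mathbb CP^2$ that contains no singular point has a leaf with hyperbolic holonomy.

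**Case II: the union $C$ of invariant algebraic curves is non-empty.** By a theorem of Cerveau and Lins Neto [CLN], a foliation of degree $d$ with a nodal invariant curve of degree $d+2$ is given by a closed logarithmic form with poles on this curve. In our case this would give a non-constant holomorphic first integral near a singular point outside $C$, which exists by (8). That is impossible at a complex hyperbolic point. Hence $m<d+2$.

So some singular point $P$ is a smooth point of $C$. Let $K$ be the component of $C$ through $P$. Let $L$ be the leaf containing the other separatrix of $P$, and let $\alpha$ be a small loop around $P$ on it, oriented so that $|\nu|<1$.

The leaf $L$ is not algebraic, so $(\overline L)'$ is saturated and meets $K$. Whether the common point is regular or singular, $(\overline L)'$ contains a piece of $K$. Hence $K\subset\overline L$.

In particular, $L$ enters the bidisc at $P$ off the separatrices, so it contains a point $q\in T\setminus\{0\}$. The points $\nu^nq\in L$ tend to $0$. By holonomy, no point of $L$ is isolated in a cross-section. We have a base of type (ii). ∎

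*Proof of Lemma 2.* We may assume that the circle is $\{|z|=1,\ w=0\}$. Put $f_\varepsilon=wz^{-\lambda_\varepsilon}$. The holonomy along the circle is multiplication by $\nu_\varepsilon=e^{2\pi i\lambda_\varepsilon}$, and $|\nu|\neq1$.

For an infinitesimal conjugacy, single-valuedness means that the holomorphic function $X$ satisfies (7). Hence $\dot\nu=0$ and $X=cw$. So $\dot\lambda=0$, and the conjugacy is represented by $Z_0+cw\,\partial_w$. Here $Z_0$ is the holomorphic vector field defined by $\dot z+Z_0z=\dot w+Z_0w=0$.

For an affine structure, the form $\varphi(f)df$ in (2) is invariant under $f\mapsto\nu f$. So it equals $c\,df/f$. Write $\omega=u\,(z\,dw-\lambda w\,dz)$, where $u$ does not vanish. Then
$$\eta=\frac{du}{u}+(1+\lambda)\frac{dz}{z}+c\left(\frac{dw}{w}-\lambda\frac{dz}{z}\right).$$
This form is meromorphic in the bidisc. It has a pole on $\{w=0\}$ if $c\ne0$, and on $\{z=0\}$ if $c=0$. ∎

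*Proof of Lemma 3.* By assumption, continuation from $0\in W$ gives a well-defined germ $\sigma_x$ at each $x\in L$. Call a point $y\in\overline L$ *good* if some neighborhood of $y$ in $\mathbb CP^2$ carries a structure $\tau$ with $\tau_x=\sigma_x$ at all points $x\in L$ of this neighborhood. By the identity theorem, the germ $\tau_y$ is then unique.

The good points form an open subset of $\overline L$ that contains $W\cap\overline L$. Continuation through flow boxes shows that the whole leaf of a good regular point is good. In particular, $L$ is good.

Next, a singular point with a good separatrix is good. Indeed, the germs $\tau_y$ along a circle on this separatrix form a single-valued structure. Lemma 2 extends it to a structure $\tau$ on the bidisc. Let $x\in L$ lie in the bidisc.

- If $x$ is off the separatrices, its local leaf accumulates on the circle. Continuation along this leaf gives $\tau_x=\sigma_x$.
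- If $x$ is on a separatrix, it is a limit of points of $L$ off the separatrices. Since $x$ is good, the identity theorem gives $\tau_x=\sigma_x$ again.

It follows that all points of $K$ are good. In case (i), every leaf of $K$ meets $W$, and every singular point of $K$ has a separatrix in $K$. In case (ii), the singular point encircled by $\alpha$ is good, and so are the nearby points of $K$. The regular points of $K$ form one leaf, so they are all good, and then so are its singular points.

Thus the germs $\tau_y$ define a structure on a connected neighborhood of $K$. We extend it using pseudoconvexity, as Lins Neto did for minimal sets in [LN]. By E. E. Levi's theorem, the domain of existence of a meromorphic function is locally pseudoconvex. By the theorem of Fujita and Takeuchi [F, T], a locally pseudoconvex unramified domain over $\mathbb CP^2$ is either Stein or $\mathbb CP^2$ itself.

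A Stein domain cannot contain a neighborhood of the saturated set $K$. Hence every meromorphic function on our neighborhood extends to $\mathbb CP^2$. We apply this to the coefficients of $\eta$, or to $\omega(Z)$. The extension agrees with $\sigma_x$ at the points of $L$ near $K$, hence along all of $L$.

Finally, an infinitesimal conjugacy is holomorphic near $K$ as a section of the normal bundle. Since $K$ meets every algebraic curve, its polar curve is empty. ∎

*Proof of Lemma 4.* A global affine structure is a rational form. By (2), each component of its polar set that meets our affine chart is an invariant algebraic curve. By Lemma 2, such a component passes through every singular point. This contradicts (8). ∎
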